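\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Gh}{\widehat{\mathbf{G}}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\MFG}{\mathcal{M}_{\mathrm{FG}}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\x}{\mathfrak{X}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Otop}{\mathscr{O}^{\mathrm{top}}}
\newcommand{\MU}{\mathrm{MU}}
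\newcommand{\KU}{\mathrm{KU}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\eo}{\mathrm{eo}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Rb}{\overline{R}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{main}{Main theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{On connective higher real $K$-theories and Lurie's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gorbounov--Mahowald curves $y^{p-1}=x^p+a_1x^{p-1}+\cdots+a_p$ have long been expected to give rise to a connective ring spectrum $\eo_{p-1}$, an analogue of $\tmf$ of height $p-1$. We construct $\eo_{p-1}$ for every odd prime $p$ and prove that it can be taken to be an $\E_\infty$-ring if and only if $p\leq 7$. More generally, at a prime $p\equiv 1$ modulo $d$, the moduli stack of all curves $y^d=x^{d+1}+\cdots+a_{d+1}$ is realised by an $\E_\infty$-ring precisely when $d$ is $2$, $3$, $4$, or $6$. In particular, there are connective even $\E_\infty$-rings with polynomial homotopy groups at heights $3$, $4$, and $6$.
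\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

Lurie's theorem turns families of one-dimensional $p$-divisible groups into $\E_\infty$-rings; a complete proof is given by Davies in \cite{Dav}. It yields periodic theories of every height, among them the topological automorphic forms of Behrens--Lawson \cite{BL10}. It does not directly yield analogues of the connective ring $\tmf$. Much of the usefulness of $\tmf$ comes from the fact that its Adams--Novikov $E_2$-page is the cohomology of a small polynomial Hopf algebroid. This Hopf algebroid classifies \emph{all} Weierstrass cubics \cite{Mat16}, and the singular ones carry no $p$-divisible group of height two.

There is a natural candidate for such an analogue at height $p-1$. Gorbounov--Mahowald \cite{GM00} found a Lubin--Tate formal group of height $p-1$ inside the formal Jacobian of the curves
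\[y^{p-1}=x^p+a_1x^{p-1}+\cdots+a_p,\]
and used it to study the higher real $K$-theory $\mathrm{EO}_{p-1}$ of Hopkins--Miller. These curves and the substitutions $x\mapsto x+r$ define a Hopf algebroid
\[\left(\Z_p[a_1,\ldots,a_p],\ \Z_p[a_1,\ldots,a_p,r]\right),\qquad |a_i|=2i(p-1),\quad |r|=2(p-1).\]
For $p=3$ it computes $\tmf$. For larger $p$, the hoped-for ring spectrum with this Adams--Novikov $E_2$-page is called $\eo_{p-1}$. Hill studied it in \cite{Hil06}, and computed the homotopy groups of $\eo_4$ in \cite{Hil08} on the assumption that it exists. We are not aware of a construction for any $p\geq 5$.

\begin{main}[Version 1]
The ring spectrum $\eo_{p-1}$ exists for every odd prime $p$. It can be taken to be an $\E_\infty$-ring if and only if $p$ is $3$, $5$, or $7$.
\end{main}

The dividing line depends on the exponent of $y$ and not on the prime. Write $\M_d$ for the moduli stack of curves $y^d=f(x)$ with $f$ monic of degree $d+1$, allowing repeated roots. At a prime $p\equiv 1$ modulo $d$, this stack carries a one-dimensional formal group. A \emph{realisation} of $\M_d$ is a connective ring spectrum whose associated stack over the moduli of formal groups is $\M_d$. See Theorem~\ref{main} for the precise form of the following statement.

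\begin{main}[Version 2]
Let $d\geq 2$ and $p\equiv 1$ modulo $d$. The stack $\M_d$ has a realisation by a homotopy commutative ring spectrum. It has a realisation by an $\E_\infty$-ring if and only if $d$ is $2$, $3$, $4$, or $6$.
\end{main}

We record two consequences in \S\ref{apps}.
\begin{itemize}
\item There are $\E_\infty$-rings $\eo_4$ at the prime $5$ and $\eo_6$ at the prime $7$. Their $K(4)$- and $K(6)$-localisations have forms of $\mathrm{EO}_4$ and $\mathrm{EO}_6$ as factors.
\item For $d=3,4,6$ and $p>d+1$ with $p\equiv 1$ modulo $d$, there is an $\E_\infty$-ring with homotopy groups $\Z_p[a_2,\ldots,a_{d+1}]$, finite free over $\Z_p[v_1,\ldots,v_d]$. By contrast, $\mathrm{BP}\langle n\rangle$ has no $\E_\infty$-structure for $n\geq 4$ \cite{Law18,Sen24}.
\end{itemize}

The closest earlier result is due to Behrens--Hopkins \cite{BH11}. They show that for odd $p$, the spectrum $\mathrm{EO}_{p-1}$ occurs in the $K(p-1)$-localisation of topological automorphic forms for an imaginary quadratic field exactly when $p\leq 7$. That theorem concerns one point of a Shimura stack. It neither produces $\eo_{p-1}$ nor excludes $\E_\infty$-structures obtained by other means.

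Several of our ideas have earlier sources. Over the complex numbers, the behaviour of these curves along the discriminant is part of the work of Deligne--Mostow \cite{DM86,Mos86}. Hill--Lawson \cite{HL10} removed tame orbifold points from Shimura curves to obtain even $\E_\infty$-rings of height two. The $K(1)$-local treatment of a cusp follows the construction of $\tmf$ in \cite{Beh14}, and our passage to connective covers is modelled on \cite{Mat16}. Lawson--Naumann \cite{LN12} used the power operation on the ordinary locus as a test for $\E_\infty$-structures at height two.

\subsection*{Outline}
We state the main theorem in \S\ref{statement} and study the geometry of $\M_d$ in \S\ref{geometry}. Lurie's theorem applies where $f$ is separable. In \S\ref{extension} we show that for $d=3,4,6$ it also applies to a tamely ramified cover of the complement of a single cusp. In \S\ref{gluing} we reduce the construction of a realisation to that of a finite diagram of local realisations; the main point is a gap theorem. These diagrams are built in \S\ref{constructions}. In \S\ref{obstruction} we show that an $\E_\infty$-structure extends the canonical lift of Frobenius across the discriminant, and that this forces $d-2$ to divide $2d$. Applications are given in \S\ref{apps}.

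\addcontentsline{toc}{section}{Conventions}
\section*{Conventions}

Fix an integer $d\geq 2$ and a prime $p\equiv 1$ modulo $d$. In particular $\mu_d\subseteq\Z_p^\times$.

\subsection*{Spectra and formal groups}
A \emph{ring spectrum} is a commutative monoid in the homotopy category of spectra. We write $\otimes$ for the smash product and $\MU^\wedge_*Y$ for $\pi_*(\MU\otimes Y)^\wedge_p$; comodule structures on these groups are understood in the $p$-complete sense. Weight $t$ means topological degree $2t$. If $Y$ has only even cells, $\FF_Y$ is the sheaf on the moduli stack of formal groups $\MFG$ defined by $\MU_*Y$, or any pullback of this sheaf. The cotangent line of a formal group is $\omega$.

\subsection*{Lurie's theorem}
We use the following form of \cite[\textsection1]{Dav}, first stated in \cite[Th.8.1.4]{BL10}. There is an \'etale sheaf of $\E_\infty$-rings $\Otop$ on formal Deligne--Mumford stacks which are formally \'etale over the moduli stack of one-dimensional $p$-divisible groups of height $d$, subject to finiteness conditions. These conditions hold for smooth formal stacks of finite type over $\Z_p$, and for finite quotients of Lubin--Tate spaces. On an affine object, the value of $\Otop$ is $p$-complete, even, and Landweber exact. Its $\pi_{2t}$ is naturally $\omega^t$, and its formal group is naturally that of the $p$-divisible group.

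\subsection*{Diagrams}
The following is proved by extending over the skeleta of the nerve; compare \cite{DKS89}.

\begin{lemma}\label{lift}
Let $\mathcal{I}$ be a finite poset whose nerve has dimension at most $m$, and let $\mathcal{C}$ be an $\infty$-category.
\begin{enumerate}
\item A diagram $R_\bullet\colon\mathcal{I}\to\mathrm{h}\mathcal{C}$ lifts to $\mathcal{C}$ if $\pi_i\Map(R_I,R_J)=0$ for all $I<J$ and $0<i\leq m$.
\item Given $Q_\bullet,R_\bullet\colon\mathcal{I}\to\mathcal{C}$ with $\pi_i\Map(Q_I,R_J)=0$ for all $I<J$ and $0<i\leq m$, every transformation $Q_\bullet\to R_\bullet$ in $\mathrm{h}\mathcal{C}$ lifts to $\mathcal{C}$, uniquely up to homotopy.
\end{enumerate}
\end{lemma}

\section{The statement of the main theorem}\label{statement}

\begin{mydef}
Let $A=\Z_p[a_1,\ldots,a_{d+1}]$, and let $C$ be the projective plane curve over $A$ with affine equation
\[y^d=f(x)=x^{d+1}+a_1x^d+\cdots+a_{d+1}.\]
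The group $\G_a\rtimes\G_m$ acts by $x\mapsto\lambda^dx+r$ and $y\mapsto\lambda^{d+1}y$. Thus $x$ and $r$ have weight $d$, $y$ has weight $d+1$, and $a_i$ has weight $di$. Define
\[\M=\M_d=[\Spec A/(\G_a\rtimes\G_m)].\]
\end{mydef}

The subgroup $\mu_d\subseteq\G_m$ acts trivially on $A$, and acts on $C$ by scaling $y$. The global sections of the dualising sheaf of $C$ have the basis $x^i\dd x/y^j$ with $0\leq i<j\leq d-1$. These are eigenvectors for $\mu_d$, and the eigenspace with $j=1$ has rank one.

\begin{mydef}
The formal Picard group of $C$ is a module over $\Z_p[\mu_d]$, so it splits into eigengroups. Let $\Gh$ be the one-dimensional summand whose cotangent line $\omega$ is spanned by $\dd x/y$. It defines a map $\M\to\MFG$.
\end{mydef}

The form $\dd x/y$ has weight $-1$, so $H^s(\M,\omega^t)$ is the cohomology in weight $t$ of the Hopf algebroid $(A,A[r])$.

\begin{mydef}\label{realisation}
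Let $P=\bigoplus_tH^0(\M,\FF_{\MU}\otimes\omega^t)$, an $\MU_*\MU$-comodule algebra. A \emph{realisation} of $\M$ is a connective $p$-complete ring spectrum $R$ with an isomorphism of comodule algebras $\MU_*R\simeq P$. An \emph{$\E_\infty$-realisation} is an $\E_\infty$-ring with such an isomorphism.
\end{mydef}

We will see that $\M\to\MFG$ is affine. Hence $\Spec P=\M\times_{\MFG}\Spec\MU_*$, and the Adams--Novikov $E_2$-page of a realisation is $H^*(\M,\omega^*)$. By $\eo_{p-1}$ we mean a realisation of $\M_{p-1}$.

\begin{theorem}\label{main}
Let $d\geq 2$ and let $p\equiv 1$ modulo $d$ be a prime.
\begin{enumerate}
\item The stack $\M_d$ has a realisation.
\item The stack $\M_d$ has an $\E_\infty$-realisation if and only if $d\in\{2,3,4,6\}$.
\end{enumerate}
\end{theorem}

For $d=2$ the $p$-completion of $\tmf$ is an $\E_\infty$-realisation \cite{Mat16}. \textbf{We assume $d\geq 3$ from now on.} Three loci in $\M$ govern the proof.

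\paragraph{(The discriminant)} Let $\Delta\in A$ be the discriminant of $f$. It is irreducible, of weight $d^2(d+1)$. As two roots of $f$ collide, a period of $\dd x/y$ vanishes like $\Delta^\kappa$, where
\[\kappa=\frac12-\frac1d.\]
Lurie's theorem asks for this period to be a local coordinate, which can be arranged on a ramified cover when $1/\kappa$ is an integer. This happens exactly for $d=3,4,6$.

\paragraph{(The cusp)} Let $c$ be the point $f=x^d(x-1)$ in characteristic $p$. No cover repairs the $p$-divisible group here, but the formal group has height one, so $K(1)$-local methods apply.

\paragraph{(The wild point)} If $p=d+1$, let $\xi$ be the point $f=x^p-x$ in characteristic $p$. It has an automorphism of order $p$, which is responsible for the torsion in $\eo_{p-1}$. When $p>d+1$, all mentions of $\xi$ should be ignored.

\section{The geometry of the moduli stack}\label{geometry}

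\subsection{A flat cover and the height}
The Cartier operator sends $\dd x/y=f^{(p-1)/d}\dd x/y^p$ to a multiple of $\dd x/y$. This shows that, up to a unit of $\F_p$, the Hasse invariant $v_1$ of $\Gh$ is the coefficient of $x^{p-1}$ in $f^{(p-1)/d}$. In particular $v_1(c)\neq 0$, and $v_1=a_1$ if $p=d+1$.

\begin{lemma}\label{cover}
There is a finite flat surjection $w\colon\W=[\Spec A'/\G_m]\to\M$, where $A'$ is a polynomial ring on $d$ generators of positive weights prime to $p$. There is also a finite $p$-local spectrum $X$ with even cells such that $\FF_X\simeq w_*\OO$. The map $\M\to\MFG$ is affine.
\end{lemma}

\begin{proof}
If $p>d+1$, a unique translation makes $a_1=0$. We take $A'=\Z_p[a_2,\ldots,a_{d+1}]$, $w=\mathrm{id}$, and $X=\Sph$.

Suppose $p=d+1$. Let $\W$ classify a curve together with a root of $f$. Moving this root to $0$ gives $A'=\Z_p[a_1,\ldots,a_d]$, and $w_*\OO$ corresponds to $A[x]/f$. The class $\alpha_1\in H^1(\M,\omega^d)$ is the Bockstein of $v_1=a_1$. As $a_1\mapsto a_1+pr$, it is a unit multiple of $[r]$. Hence $\FF_{C\alpha_1}$ is isomorphic to the span of $1$ and $x$. Take $X$ to be the summand $\Sym^{p-1}(C\alpha_1)$ of $(C\alpha_1)^{\otimes(p-1)}$. Its cells lie in dimensions $0,2d,\ldots,2d^2$.

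The stack $\M\times_{\MFG}\Spec\MU_*$ is the quotient by $\G_a$ of $\Spec A[b_1,b_2,\ldots]$, the scheme of coordinates on $\Gh$ compatible with $\dd x/y$. A suitable generator $\tilde v_1\in\MU_{(p)*}$ gives an invariant function congruent to $a_1$ modulo $p$. Translation by $r$ adds $r$ to $(a_1-\tilde v_1)/p$. So the quotient is the affine scheme on which this function vanishes.
\end{proof}

By the thick subcategory theorem, $X\otimes-$ is conservative on $p$-local spectra.

\begin{notation}
Let $\mathcal{Z}\subseteq\M$ be the closed locus where $f$ has only one geometric root, and let $\Mb$ be its complement. Let $\M^\circ$ be the locus $\Delta\neq 0$, and let $\x$ be the $p$-adic completion of $\Mb$.
\end{notation}

The preimage of $\mathcal{Z}$ in $\W$ is supported at the origin, so $\Mb$ has a finite flat cover by a weighted projective stack. Thus $\Mb$ is smooth and proper of relative dimension $d-1$, with finite diagonal, and $\omega$ is ample.

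\begin{lemma}\label{stabilisers}
The points of $\Mb$ in characteristic $p$ other than $\xi$ have \'etale automorphism groups of order prime to $p$. The automorphism group of $\xi$ is $F=C_p\rtimes\mu_{d^2}$.
\end{lemma}

\begin{proof}
This is clear if $p>d+1$. If $p=d+1$, an automorphism group acts on the scheme of roots, which has length $p$. By Lemma~\ref{cover}, the stabiliser of a root is cyclic of order prime to $p$. So if $p$ divides the order of the group, the action is transitive. There are at least two roots, so they are all simple, and they are permuted by a translation of order $p$. The point is therefore $\xi$, whose automorphisms are the $x\mapsto\lambda^dx+r$ with $\lambda^{d^2}=1$ and $r\in\F_p$.
\end{proof}

\begin{prop}\label{height}
If $f$ has $m\geq 2$ distinct roots over $\overline{\F}_p$, then $\Gh$ has height at most $m-1$. The sequence $(p,v_1,\ldots,v_d)$ is regular in $A'$, and $\x$ is flat over $\MFG$. Points of height $d$ exist, and they all lie in $\M^\circ$.
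\end{prop}

\begin{proof}
The point $c$ has height one, so assume all roots have multiplicity $k<d$. Let $\widetilde{C}$ be the normalisation of $C$. Above a root of multiplicity $k$, the form $\dd x/y$ vanishes to order $(d-k)/\gcd(d,k)-1\geq 0$, and it is regular at infinity. Hence $\Pic C\to\Pic\widetilde{C}$ identifies $\Gh$ with the corresponding formal eigengroup of $\widetilde{C}$. The curve $\widetilde{C}$ is a cyclic cover of $\mathbf{P}^1$ with $m+1$ branch points, so the corresponding eigenspace of its first cohomology has rank $m-1$. This proves the bound.

It follows that $v_1,\ldots,v_d$ vanish together only at the origin of $\Spec A'/p$. They thus form a homogeneous system of parameters in a polynomial ring, and so a regular sequence. Flatness is Landweber's criterion. The first $d-1$ of them have a common zero away from the origin, and there $m=d+1$.
\end{proof}

As $\M\to\MFG$ is affine, $F$ acts faithfully on the formal group at $\xi$. The height of $\xi$ is therefore divisible by $p-1$, so it equals $d$.

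\subsection{The Kodaira--Spencer map}
Over $\M^\circ$ the curve $C$ is smooth. Let $\G$ be the eigen-summand of the $p$-divisible group of its Jacobian with formal group $\Gh$. It has dimension one and height $d$. Let $H$ be the corresponding summand of $H^1_{\mathrm{dR}}(C)$, with its Gauss--Manin connection $\nabla$. The dual of $H/\omega$ is the bundle $\omega'$ with basis $x^i\dd x/y^{d-1}$ for $0\leq i\leq d-2$. On $\Spec A[\Delta^{-1}]$ we obtain a translation-invariant basis
\[\nu=\frac{\dd x}{y}\otimes\Big(\bigwedge_{i}\frac{x^i\dd x}{y^{d-1}}\Big)^{-1}\]
of $\det H$. Let $\vol$ be the generator of the canonical bundle of $\M$ on $\Spec A$ given by $\dd a_1\wedge\cdots\wedge\dd a_{d+1}$ divided by $\dd r\wedge\dlog\lambda$. Direct computation gives
\begin{equation}\label{weights}
\mathrm{wt}(\nu)=\tfrac12d(d-2)(d+1),\qquad \mathrm{wt}(\vol)=\tfrac12d^2(d+3).
\end{equation}

\begin{prop}\label{KS}\leavevmode
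\begin{enumerate}
\item The Kodaira--Spencer map $\omega\otimes\omega'\to\Omega^1_{\M^\circ}$ is an isomorphism. Hence $\G$ makes the completion of $\M^\circ$ formally \'etale over the moduli stack of $p$-divisible groups.
\item Its determinant sends $(\dd x/y)^d\nu^{-1}$ to a $\Z_p^\times$-multiple of $\vol/\Delta$.
\item We have $\nabla\nu=\kappa\dlog\Delta\otimes\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
The stack $\M^\circ$ is a $\mu_d$-gerbe over the moduli of the branch divisor $D\subseteq\mathbf{P}^1$ with its marked point $\infty$. Its cotangent space is $H^0(\mathbf{P}^1,(\Omega^1)^{\otimes 2}(D))$. The Kodaira--Spencer map is given by multiplying differentials, and the products $x^i(\dd x)^2/f$ with $0\leq i\leq d-2$ form a basis of this space. Formal \'etaleness follows from the deformation theory of $p$-divisible groups \cite{Ill85}.

The image in part 2 is $\vol$ times a unit of $A[\Delta^{-1}]$, so it has the form $u\Delta^j\vol$ with $u\in\Z_p^\times$. By (\ref{weights}), the source has weight $-\frac12d^2(d-1)$, which forces $j=-1$.

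For part 3 we may invert $p$. Write $\nabla\nu=\vartheta\otimes\nu$. The form $\vartheta$ is closed and of weight zero. By the regularity theorem \cite{Del70} it has at most a logarithmic pole along $\Delta$, with a constant residue $\varrho$. Then $\vartheta-\varrho\dlog\Delta$ is a regular form of weight zero, so it vanishes. The connection descends to $\M^\circ$, so contracting with the Euler vector field gives $\varrho=\mathrm{wt}(\nu)/\mathrm{wt}(\Delta)=\kappa$.
\end{proof}

\section{Extending over the discriminant}\label{extension}

In this section $d\in\{3,4,6\}$. Let $\mathcal{U}\subseteq\Mb$ be the open locus where all roots have multiplicity less than $d$. Its special fibre is the complement of $c$.

Over $\M^\circ$, let $\mathcal{A}$ be the part of the Jacobian on which $\mu_d$ acts through faithful characters. As $d$ is invertible, this is an abelian scheme, with a polarisation of degree prime to $p$ and an action of $\Z[\zeta_d]$. There are only two faithful characters. So the cotangent space of $\mathcal{A}$ is $\omega\oplus\omega'$, and $\mathcal{A}[p^\infty]=\G\times\G^\vee$.

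\begin{lemma}\label{dvr}
Let $\OO_K$ be a discrete valuation ring with valuation $v$, and consider an $\OO_K$-point of $\mathcal{U}$ whose generic point lies in $\M^\circ$.
\begin{enumerate}
\item After a finite extension, $\mathcal{A}$ has good reduction, and $\dd x/y$ generates the line $\omega$ of its N\'eron model.
\item Suppose $f=(x^2-\delta)f_1$ with $v(\delta)>0$, where the reduction of $f_1$ is separable and prime to $x$. After a finite extension, the lattice $\omega'$ of the N\'eron model has the basis $\delta^\kappa\dd x/y^{d-1}$ and $x^i\dd x/y^{d-1}$ for $1\leq i\leq d-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a finite extension, the line marked by $\infty$ and the roots $e_i$ has a stable model. Its normalisation $\mathcal{C}$ in $C$ is a semistable curve and an admissible $\mu_d$-cover \cite{ACV03}. The special fibre of the marked line has a main component with coordinate $x$. The other components have coordinates $x'=(x-e_i)/\rho$ with $v(\rho)>0$.

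Each node cuts off $k$ roots, where $2\leq k<d$. A node of $\mathcal{C}$ above it therefore has a nontrivial stabiliser, of order $d/\gcd(d,k)$. So no faithful character occurs in the homology of the dual graph of $\mathcal{C}$, and $\mathcal{A}$ has good reduction.

The cotangent space of the N\'eron model is the faithful part of the sections of the dualising sheaf of $\mathcal{C}$. The form $\dd x/y$ has valuation zero on the main component. On another component we have $\dd x=\rho\,\dd x'$ and $v(y)\leq kv(\rho)/d$, where $k<d$ is the number of roots congruent to $e_i$. There $\dd x/y$ has positive valuation. This proves part 1.

In part 2 there is one other component, with $v(\rho)=v(\delta)/2$ and $v(y)=v(\delta)/d$. On it, $x^i\dd x/y^{d-1}$ has valuation
\[\Big(\frac{i+1}{2}-\frac{d-1}{d}\Big)v(\delta).\]
This is $-\kappa v(\delta)$ for $i=0$ and is positive for $i\geq 1$. So the listed forms are regular. The first reduces to a nonzero form on this component. The others vanish there and are independent on the main component. Hence they form a basis.
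\end{proof}

\begin{theorem}\label{orbifold}
There is a smooth formal algebraic space $\mathfrak{N}$ over $\Z_p$ with an action of a finite group $\Pi$, a finite invariant map $\pi\colon\mathfrak{N}\to\x\setminus\{c\}$, and an equivariant $p$-divisible group on $\mathfrak{N}$ extending $\G$, with the following properties.
\begin{enumerate}
\item[(C1)] The $p$-divisible group defines a formally \'etale map to the moduli stack of $p$-divisible groups. Its formal group is equivariantly isomorphic to $\pi^*\Gh$.
\item[(C2)] The inertia groups of $\pi$ have order prime to $p$, and $(\pi_*\OO)^\Pi=\OO$.
\end{enumerate}
Over $\Delta\neq 0$, the map $\pi$ is a $\Pi$-torsor.
\end{theorem}

\begin{proof}
Let $\N^\circ\to\M^\circ$ be the torsor of bases of $\mathcal{A}[4]$, with group $\Pi=\mathrm{GL}_{2d}(\Z/4)$. Let $\N$ be the normalisation of $\mathcal{U}$ in $\N^\circ$. Let $\mathcal{S}$ be the quasi-projective moduli scheme of abelian schemes with polarisation, $\Z[\zeta_d]$-action, and level structure of the same type as $\mathcal{A}$. The prime $p$ splits in $\Z[\zeta_d]$. By the Serre--Tate theorem, the one-dimensional summand of the $p$-divisible group makes the completion of $\mathcal{S}$ formally \'etale over the moduli of $p$-divisible groups \cite[Th.7.3.1]{BL10}. In particular, $\mathcal{S}$ is smooth of relative dimension $d-1$.

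We show that $\N^\circ\to\mathcal{S}$ extends to an \'etale map near the special fibre of $\N$. Statements about $\N$ are checked on \'etale charts.

\emph{The map extends.} Let $\N'$ be the normalised closure of its graph in $\N\times\mathcal{S}$. By Lemma~\ref{dvr} and the valuative criterion, $\N'\to\N$ is proper. By the same lemma, $\dd x/y$ generates the pullback of $\omega$ from $\mathcal{S}$ at every point of codimension one in $\N'$, and hence everywhere.

Consider a fibre of $\N'\to\N$ in characteristic $p$. On it $\omega$ is trivial. The line bundle $\det H$ is torsion, since the conjugate filtration identifies it with its own Frobenius pullback. Hence the determinant of the Hodge bundle,
\[\omega\otimes\det\omega'=\omega^2\otimes(\det H)^{-1},\]
is torsion on the fibre. This bundle is ample on $\mathcal{S}$ \cite[Ch.V]{FC90}, and the fibre is proper and finite over $\mathcal{S}$. So the fibre is finite. By Zariski's main theorem, $\N'\to\N$ is an isomorphism over a neighbourhood of the special fibre. Replace $\N$ by this neighbourhood.

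\emph{The formal groups agree.} The two formal groups on $\N$ are identified on $\N^\circ$. A point of codimension one outside $\N^\circ$ has characteristic zero. There an isomorphism of formal groups is determined by its derivative, using logarithms, and the derivative is a unit by Lemma~\ref{dvr}. So the isomorphism extends over all points of codimension one, and then over $\N$ by normality.

\emph{The map is quasi-finite along the special fibre.} Otherwise some fibre of $\N\to\mathcal{S}$ contains a curve, on which $\Gh$ has constant height $h$. The closure of its image in $\Mb$ adds at most the point $c$. As $c$ has height one, semicontinuity shows that the height is $h$ on the whole closure. Then $v_h$ trivialises a positive power of $\omega$ on a proper curve. This contradicts the ampleness of $\omega$.

\emph{The map is \'etale.} By purity of the branch locus \cite[Tag 0BMB]{Stacks}, it suffices to check this in codimension one. On $\N^\circ$ it follows from Proposition~\ref{KS}. The remaining points lie over the generic point of the discriminant, in characteristic zero. Let $z$ be a uniformiser at such a point, and let $e$ be the ramification index, so that $\Delta$ is a unit times $z^e$.

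By Lemma~\ref{dvr}(2), the number $e\kappa$ is an integer. Moreover, a generator of the inertia group acts on the cotangent space of the special fibre of $\mathcal{A}$ with eigenvalues $1$ and $\zeta^{e\kappa}$, where $\zeta$ is a primitive $e$th root of unity. The inertia group acts faithfully on level structures, hence on this abelian variety, hence on its cotangent space. So $e\kappa$ is prime to $e$. As $1/\kappa$ is an integer, $e\kappa$ also divides $e$. We conclude that $e\kappa=1$.

By Proposition~\ref{KS}(2) and Lemma~\ref{dvr}(2), the determinant of the differential of $\N\to\mathcal{S}$ sends a generator to a unit times $\Delta^{\kappa-1}\vol$. This form vanishes on $\N$ to order
\[e(\kappa-1)+(e-1)=e\kappa-1=0.\]
So the map is \'etale.

Let $\mathfrak{N}$ be the completion of $\N$. We have proved (C1). An automorphism of a point of $\mathfrak{N}$ fixes the level structure, so it acts trivially on $\mathcal{A}$ and on $\Gh$. It is therefore trivial by Lemma~\ref{cover}, and $\mathfrak{N}$ is a formal algebraic space.

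An inertia group of $\pi$ acts faithfully on the fibre of $\mathcal{A}$. It preserves the polarisation, so it acts faithfully on the fibre of $\G$. It acts trivially on the formal group, which is pulled back along $\pi$. So it acts faithfully on the \'etale part, whose height is at most $d-1<p-1$. The group $\mathrm{GL}_h(\Z_p)$ has no element of order $p$ when $h<p-1$. This proves the first half of (C2), and the second half holds because $\mathcal{U}$ is normal.
\end{proof}

\section{Gluing and connective covers}\label{gluing}

We return to an arbitrary $d\geq 3$. For a section $g$ of a positive power of $\omega$ on the special fibre of $\M$, let $\x_g\subseteq\x$ be the locus $g\neq 0$, and put $P_g=P[g^{-1}]^\wedge_p$. A \emph{realisation} of $\x_g$ is a $p$-complete $E(d)$-local ring spectrum $T$ with an isomorphism of comodule algebras $\MU^\wedge_*T\simeq P_g$.

\subsection{Atlases}

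\begin{lemma}\label{chart}
Let $\pi\colon\Spf B\to\x_g$ be a finite map from a smooth affine formal scheme, invariant under a finite group $\Pi$. Suppose we are given an equivariant $p$-divisible group satisfying (C1) and (C2). Then the $\E_\infty$-ring $\Otop(\Spf B)^{h\Pi}$ is naturally a realisation of $\x_g$.
\end{lemma}

\begin{proof}
Write $T=\Otop(\Spf B)$. It is $p$-complete and $E(d)$-local, and so is $T^{h\Pi}$. If $Y$ has even cells, then (C1) and (C2) give
\[H^s(\Pi,\pi_{2t}(T\otimes Y/p))=H^s(\x_g,\FF_Y\otimes\omega^t/p).\]
By Lemma~\ref{cover}, this vanishes for $s>0$ if $Y=\MU$ or if $Y=X\otimes Y'$ with $Y'$ again having even cells. Hence the functor $Y'\mapsto(T\otimes X\otimes Y'/p)^{h\Pi}$ preserves the colimit of the skeleta of $\MU$. In other words,
\[\MU\otimes T^{h\Pi}/p\to(\MU\otimes T/p)^{h\Pi}\]
becomes an equivalence after smashing with $X$, so it is an equivalence. Thus $\MU^\wedge_*T^{h\Pi}=(\MU^\wedge_*T)^\Pi=P_g$.
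\end{proof}

The stack $\x_\Delta$ has a finite \'etale cover by an affine formal scheme, obtained by ordering the roots and moving the first two to $0$ and $1$. Passing to a Galois closure and using Proposition~\ref{KS}, we see that $\Otop(\x_\Delta)$ is a realisation of $\x_\Delta$, for every $d$.

\begin{notation}\label{opens}
Put $g_0=\Delta$ and $g_1=v_1$. The discriminant locus in the special fibre of $\x$ is irreducible and contains $c$. So the locus $g_0=g_1=0$ has dimension $d-3$, and it contains neither $c$ nor $\xi$. As $\omega$ is ample, we may choose $g_2,\ldots,g_{d-1}$ which vanish at $c$ and $\xi$ and have no common zero on this locus.

Let $\mathcal{I}$ be the poset of nonempty subsets of $\{0,\ldots,d-1\}$. For $I\in\mathcal{I}$, write $\x_I$ and $P_I$ for the objects associated with $\prod_{i\in I}g_i$. The $\x_I$ cover $\x$. Only $\x_{\{0\}}$ contains $\xi$, and only $\x_{\{1\}}$ contains $c$.
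\end{notation}

\begin{mydef}
An \emph{atlas} is a commutative monoid $R_\bullet$ in the homotopy category of $\mathcal{I}$-diagrams of spectra, together with the structure of a realisation of $\x_I$ on each $R_I$. We require that the transition maps induce the restrictions $P_I\to P_J$, and that $R_{\{0\}}=\Otop(\x_\Delta)$ as a realisation. An \emph{$\E_\infty$-atlas} is a diagram of $\E_\infty$-rings with the same properties.
\end{mydef}

Given an atlas, put $\Rb=\lim_{\mathcal{I}}R_I$. The $R_I$ are $E(d)$-local, so they are $\MU$-nilpotent by the theorem of Hopkins--Ravenel \cite[Ch.8]{Rav92}. For a finite spectrum $Y$ with even cells, we may therefore filter $\Rb\otimes Y$ by the spectra
\[\lim_{\mathcal{I}}\,\mathrm{Tot}\ \tau_{\geq 2t}\big(\MU^{\otimes\bullet+1}\otimes R_I\otimes Y\big)^\wedge_p.\]
Flat descent and the theorem on formal functions identify the resulting spectral sequence as
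\begin{equation}\label{dss}
E_2^{s,2t}=H^s(\Mb,\FF_Y\otimes\omega^t)\Longrightarrow\pi_{2t-s}(\Rb\otimes Y).
\end{equation}
It converges completely, as its entries are finitely generated $\Z_p$-modules.

\subsection{A gap theorem}

\begin{prop}\label{gap}
If $p=d+1$, then $\pi_i\Rb=0$ for $-2d^2\leq i\leq-1$.
\end{prop}

\begin{proof}
Consider (\ref{dss}) for $Y=\Sph$.

\emph{Low filtration.} We claim that $E_2^{s,2t}=0$ if $s\leq d-1$ and $-2d^2\leq 2t-s\leq-1$. The cobar complex shows that $H^s(\M,\omega^t)=0$ for $t<ds$, and so in all negative stems. The local cohomology sheaves of $\omega^t$ along $\mathcal{Z}$ are concentrated in degree $d$. Hence $H^s(\M,\omega^t)\to H^s(\Mb,\omega^t)$ is surjective for $s<d-1$. For $s=d-1$ its cokernel embeds in the weight $t$ part of $H^d_{(a_1,\ldots,a_d)}(A')$. This vanishes for $t>-\frac12d^2(d+1)$, and in our range $t\geq-d^2$. The claim follows.

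\emph{High filtration.} Let $E$ be the Lubin--Tate theory of $\xi$ over $\overline{\F}_p$. Lurie's theorem gives an $F$-invariant map $R_{\{0\}}\to E$. The filtration defining (\ref{dss}), applied to $E$, is its even Whitehead filtration. So we obtain a map from (\ref{dss}) to the homotopy fixed point spectral sequence of $E^{hF}$. We extend scalars in (\ref{dss}) to $W(\overline{\F}_p)$.

Let $q$ be the map from $\Mb$ to its coarse space. By Lemma~\ref{stabilisers}, for $j>0$ the sheaf $R^jq_*\omega^t$ is supported at $\xi$, with stalk $H^j(F,\pi_{2t}E)$ after this extension of scalars. The coarse space has coherent cohomological dimension $d-1$. By the Leray spectral sequence, our map is an isomorphism on $E_2^{s,*}$ for $s\geq d$.

We recall the calculation of Hopkins--Miller; see \cite[\textsection2]{Nav10} or \cite[\textsection2]{HMS17}. The transfers in filtration zero are permanent cycles. The quotient by them is a spectral sequence with
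\[\overline{E}_2=\overline{\F}_p[D^{\pm1},\beta]\otimes\Lambda(\alpha).\]
The classes $D$, $\alpha$, $\beta$ have filtrations $0$, $1$, $2$ and stems $2pd^2$, $2d-1$, $2pd-2$. Up to units, the differentials are generated by $D\mapsto\alpha\beta^d$ and $D^d\alpha\mapsto\beta^{d^2+1}$. The surviving monomials are
\[D^k\beta^j\quad(p\mid k,\ j\leq d^2)\qquad\text{and}\qquad D^k\alpha\beta^j\quad(p\nmid k+1,\ j<d).\]

Suppose a monomial $D^k\alpha^\epsilon\beta^j\neq 1$ has stem in $[-2d^2,0]$. Then $k\leq-1$, so
\[(2pd-2)j\geq 2d^3-2d+1>2d^3-4d+2=(2pd-2)(d-1).\]
Hence $j\geq d$. This has two consequences.

First, no monomial in the stems $[-2d^2,-1]$ survives. Indeed, it could only be of the first kind, with $k\leq-p$, and its stem would then be at most $-2d^2(p+1)$.

Second, the map $E_2\to\overline{E}_2$ is bijective in the stems $[-2d^2,-1]$ and surjective in stem $0$. In particular it is injective in the stems $[-2d^2,-1]$ and surjective in the stems $[-2d^2+1,0]$. Differentials lower the stem by one, so a diagram chase shows that these two properties together pass from each page to the next. Therefore (\ref{dss}) vanishes in the stems $[-2d^2,-1]$ from a finite page onwards.
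\end{proof}

\begin{prop}\label{connective}
For every atlas, $R=\tau_{\geq0}\Rb$ is a realisation of $\M$, and $\pi_*(R\otimes X)\simeq A'$. For an $\E_\infty$-atlas, $R$ is an $\E_\infty$-realisation.
\end{prop}

\begin{proof}
For $Y=X$, the $E_2$-page of (\ref{dss}) is the cohomology of a weighted projective stack. It consists of $A'$ in filtration zero, together with classes of filtration $d-1$ in stems below $-1$. So $\tau_{\geq0}(\Rb\otimes X)$ has homotopy groups $A'$.

If $p=d+1$, the cells of $X$ lie in dimensions $0$ to $2d^2$. Proposition~\ref{gap} then shows that $(\tau_{<0}\Rb)\otimes X$ has homotopy groups only in negative degrees. If $p>d+1$, this is trivially true. In both cases $R\otimes X=\tau_{\geq0}(\Rb\otimes X)$.

As $\mathcal{Z}$ has codimension at least two, the edge maps of (\ref{dss}) give natural maps
\[\pi_{2t}(R\otimes Y)\to H^0(\M,\FF_Y\otimes\omega^t).\]
We have just seen that these are isomorphisms for $Y=X$. Now take $Y=X\otimes Y'$, where $Y'$ is finite with even cells. Attaching a cell to $Y'$ gives a short exact sequence on the left by evenness. It gives one on the right because $w_*\OO\otimes-$ has no higher cohomology on $\M$. By induction, the edge map is an isomorphism for all such $Y$, and the odd homotopy groups of $R\otimes Y$ vanish.

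Passing to the colimit over the skeleta of $\MU$, we obtain a map $\MU_*R\to P$. It becomes an isomorphism after tensoring with the free module $\MU_*X$, so it is an isomorphism. Its composite with the injection $P\to P_{\{0\}}$ is induced by the ring map $R\to R_{\{0\}}$. It is therefore a map of comodule algebras.
\end{proof}

\section{The construction of atlases}\label{constructions}

Both constructions use sparseness. The group $\mu_d$ acts trivially on the coarse space of $\x$, and acts faithfully on $\Gh$ through the central subgroup $\mu_d\subseteq\Z_p^\times$. So the obstruction groups below live in degrees divisible by $2d$. On the other hand, the nerve of $\mathcal{I}$ has dimension only $d-1$.

\subsection{Ring spectra}

\begin{prop}\label{ringatlas}
An atlas exists for every $d$.
\end{prop}

\begin{proof}
Let $J\neq\{0\}$. By Lemma~\ref{stabilisers}, the stack $\x_J$ is tame with affine coarse space, so quasi-coherent sheaves on it have no higher cohomology. In particular the class $[r]$ vanishes there. It follows that $\x_J$ is the quotient by $\G_m$ of the formal spectrum of the graded ring $A_J=H^0(\x_J,\omega^*)$, and that $\Gh$ has a homogeneous coordinate over $A_J$.

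By Proposition~\ref{height}, the Landweber exact functor theorem gives a realisation $R_J$ of $\x_J$ with $\pi_*R_J=A_J$. Its underlying spectrum can be given the structure of an $\MU$-module; see \cite[\textsection2]{HS99} or \cite{May01}. Put $R_{\{0\}}=\Otop(\x_\Delta)$.

Let $Q=R_I^{\otimes j}$, with $I\in\mathcal{I}$ arbitrary and $j\geq0$. We claim that
\begin{equation}\label{maps}
\pi_0\Map(Q,R_J)=\Hom_{\MU_*}(\MU^\wedge_*Q,A_J),\qquad\pi_i\Map(Q,R_J)=0\quad(0<i<2d-1).
\end{equation}
The ring $P_I$ is torsion-free, and $P_I/p$ is countable and flat over $\MU_*/p$. By the K\"unneth theorem, the same holds for $\MU^\wedge_*Q$. Thus
\[L=\MU^\wedge_*Q\otimes_{\MU_*}A_J/p\]
is a countably presented flat $A_J/p$-module, and so has projective dimension at most one. Its weight $t$ part consists of the sections of $\omega^t$ on a fibre product of open substacks of $\x/p$ over $\MFG$. The diagonal copy of $\mu_d$ acts by automorphisms of every point of this fibre product. So $L$ is concentrated in degrees divisible by $2d$.

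The complex $\mathrm{RHom}_{\MU_*}(\MU^\wedge_*Q,A_J)$ is derived $p$-complete, and its reduction modulo $p$ is $\mathrm{RHom}_{A_J/p}(L,A_J/p)$. Hence $\Ext^{s,t}_{\MU_*}(\MU^\wedge_*Q,A_J)$ vanishes unless $s\leq1$ and $2d\mid t$. The universal coefficient spectral sequence \cite[Ch.IV]{EKMM} now gives (\ref{maps}).

The right-hand side of the first formula in (\ref{maps}) is the set of comodule maps $\MU^\wedge_*Q\to P_J$. So the restrictions $P_I\to P_J$ define a diagram of ring spectra in the homotopy category. By Lemma~\ref{lift}(1), it lifts to a diagram of spectra. By Lemma~\ref{lift}(2), the units and products lift to maps of diagrams. The uniqueness statement of that lemma, applied to the diagrams $R_\bullet^{\otimes j}$ with $j\leq3$, gives the axioms of a commutative monoid.
\end{proof}

\subsection{$\E_\infty$-rings and the cusp}

Let $V$ be the ring of functions on the Igusa tower over $\x_{v_1}$, which classifies isomorphisms $\Gh\simeq\Gh_m$. It has an action of $\Z_p^\times$, and we put $V_1=V^{1+p\Z_p}$. The automorphism groups of points of $\x_{v_1}$ are tame and embed in $\Z_p^\times$, and so they embed in $\F_p^\times$. Hence $\Spf V_1$ is a smooth affine formal scheme, and an $\F_p^\times$-torsor over $\x_{v_1}$. It has $\Spf V$ as a pro-\'etale $(1+p\Z_p)$-torsor.

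\begin{prop}\label{einftyatlas}
An $\E_\infty$-atlas exists for $d\in\{3,4,6\}$.
\end{prop}

\begin{proof}
For $I\neq\{1\}$, the stack $\x_I$ avoids $c$. Its preimage $\mathfrak{N}_I$ in the space of Theorem~\ref{orbifold} is finite over the affine coarse space of $\x_I$, so it is affine. By Lemma~\ref{chart}, the $\E_\infty$-rings $R_I=\Otop(\mathfrak{N}_I)^{h\Pi}$ define the atlas away from $\{1\}$. It remains to construct $R_{\{1\}}$ together with a map to the limit of the $R_I$ with $I\supsetneq\{1\}$.

For $I\supsetneq\{1\}$, the ring $R_I$ is $K(1)$-local. Its completed $K$-homology in degree zero is the ring $V_I$ of functions on the Igusa tower over $\x_I$. The $K(1)$-local power operations give compatible lifts of Frobenius $\psi$ on the $V_I$, commuting with $\Z_p^\times$. These $\x_I$ cover the complement of a finite subset of $\x_{v_1}$, which has codimension $d-1\geq2$ in the special fibre. By Hartogs' lemma, $\psi$ restricts to a lift of Frobenius on $V=\bigcap V_I$. So $V_*=V[u^{\pm1}]$, with $|u|=2$, is a graded $\theta$-algebra with Adams operations, and it maps compatibly to each $V_I[u^{\pm1}]$.

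We now use the obstruction theory of Goerss--Hopkins \cite{GH}, as summarised in \cite[Th.7.1]{Beh14}. Let $M_*$ be $V_*$ or $V_I[u^{\pm1}]$. Write $H^{s,t}$ for the Andr\'e--Quillen cohomology of the $\theta$-algebra $V_*$ with coefficients in $\Omega^tM_*$. The theory gives the following.
\begin{itemize}
\item The obstructions to realising $V_*$ by a $K(1)$-local $\E_\infty$-ring lie in $H^{s,s-2}$ for $s\geq3$.
\item The obstructions to realising the map $V_*\to V_I[u^{\pm1}]$ lie in $H^{s,s-1}$ for $s\geq2$.
\item There is a spectral sequence from $H^{s,t}$ to $\pi_{t-s}$ of the space of such realisations of the map.
\end{itemize}
The ring $V$ is formally smooth, with finitely generated projective module of continuous differentials $\Omega_V$. As in the proof of \cite[Lm.7.5]{Beh14}, $H^{*,t}$ is therefore computed by the fibre of a map
\[\mathrm{R}\Gamma_c\big(\Z_p^\times,\Hom_V(\Omega_V,M_t)\big)\to\mathrm{R}\Gamma_c\big(\Z_p^\times,\Hom_V(\psi^*\Omega_V,M_t)\big).\]
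Both terms are concentrated in degree zero, by Galois descent along $V_1\to V$ and because $\F_p^\times$ has order prime to $p$. The subgroup $\mu_d$ acts trivially on $V$, and acts on $M_t$ through the $(t/2)$th power of a faithful character. Hence $H^{s,t}=0$ unless $s\leq1$ and $2d\mid t$.

So there is a $K(1)$-local $\E_\infty$-ring $R_{\{1\}}$ with $K$-homology $V_*$. Descent along the Igusa tower gives $\MU^\wedge_*R_{\{1\}}=P_{\{1\}}$. The maps $V\to V_I$ are realised uniquely up to homotopy, and the corresponding components of $\Map(R_{\{1\}},R_I)$ have $\pi_i=0$ for $0<i<2d-1$. The argument of Lemma~\ref{lift}(2), applied to these components in the $\infty$-category of $\E_\infty$-rings, gives the required map to the limit.
\end{proof}

\section{Lifts of Frobenius and a proof of Theorem~\ref{main}}\label{obstruction}

We keep the rings $V$ and $V_1$, now for arbitrary $d\geq3$, and write $V^\circ=V[\Delta^{-1}]^\wedge_p$ and $V_1^\circ=V_1[\Delta^{-1}]^\wedge_p$. On these rings the $p$-divisible group $\G$ is ordinary. Its quotient by the canonical subgroup $\Gh[p]$ is a deformation of its Frobenius pullback. By Proposition~\ref{KS}(1), there is a unique lift of Frobenius $\psi_{\mathrm{can}}$ on $V_1^\circ$ classifying this deformation. It extends uniquely to $V^\circ$.

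\begin{prop}\label{extends}
If $\M$ has an $\E_\infty$-realisation $R$, then $\psi_{\mathrm{can}}$ preserves the subring $V\subseteq V^\circ$.
\end{prop}

\begin{proof}
By flat base change, $\pi_0L_{K(1)}(\KU\otimes R)=V$. The power operation gives a $\Z_p^\times$-equivariant lift of Frobenius $\psi$ on $V$. We show that $\psi=\psi_{\mathrm{can}}$.

Choose a point of height $d$ over $\overline{\F}_p$, and let $E$ be its Lubin--Tate theory. By Propositions~\ref{height} and \ref{KS}, the map $\x\to\MFG$ is formally \'etale at all such points. Hence $\pi_*L_{K(d)}(E\otimes R)$ is the ring of continuous $E_*$-valued functions on a profinite set. This set consists of the pairs of a point of height $d$ and an isomorphism of its formal group with the chosen one.

Invert the idempotents corresponding to neighbourhoods of the tautological pair, and then $K(d)$-localise. The result is $E$. This gives a map of $\E_\infty$-rings $R\to E$ inducing the completion $\Spf E_0\to\x_\Delta$ at the chosen point. It induces a map
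\[V\to V^\circ\to V_E=\pi_0L_{K(1)}(\KU\otimes E)\]
which commutes with the power operations $\psi$.

Modulo transfers, the $p$th power operation on $E_0$ classifies the quotient of the universal deformation by its universal subgroup of order $p$. Its specialisation to the kernel of Frobenius is the relative Frobenius; see \cite{AHS04} and \cite[Th.B]{Rez09}. Over $\pi_0L_{K(1)}E$ the power operation specialises to $\psi$, and the universal subgroup specialises to the canonical one. So the maps $\psi$ and $\psi_{\mathrm{can}}$ from $V_1$ to $V_1^\circ$, followed by the map to $V_E$, classify the same deformation. By formal \'etaleness these two composites agree.

Finally, $V_1^\circ\to V_E$ is injective. Indeed, modulo $p$ it is a flat equivariant map to a nonzero ring, and its source is a product of domains permuted transitively by $\F_p^\times$. Hence $\psi=\psi_{\mathrm{can}}$ on $V_1$, and so on its ind-\'etale extension $V$.
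\end{proof}

\begin{prop}\label{divisors}
If $\psi=\psi_{\mathrm{can}}$ preserves $V$, then $1/\kappa$ is an integer.
\end{prop}

\begin{proof}
Choose a connected affine open $\Spf B\subseteq\Spf V_1$ which contains a point above $c$ and on which $\Spf B\to\M$ lifts to $\Spec A$. Then $\psi$ restricts to a finite flat endomorphism of the regular domain $B$. The element $\Delta$ is nonzero and not invertible in the domain $B/p$. Define $j\in B$ by $\psi^*\vol=j\cdot\vol$.

Over $B[\Delta^{-1}]^\wedge_p$, the isogeny $\G\to\psi^*\G$ induces a horizontal map $\Phi\colon\psi^*H\to H$ which preserves $\omega$ and is invertible after inverting $p$. Write
\[\Phi(\psi^*(\dd x/y))=\lambda\,\dd x/y,\qquad(\det\Phi)(\psi^*\nu)=\mu\,\nu.\]
On the Igusa tower, $\Phi$ multiplies the standard differential of $\Gh_m$ by $p$. This differential and $\dd x/y$ differ by a unit on the whole tower over $B$. As $\psi$ preserves $V$, the element $\lambda/p$ is therefore a unit of $B$.

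By Proposition~\ref{KS}(3), horizontality gives
\[\dlog\mu=\kappa\dlog\frac{\psi(\Delta)}{\Delta}.\]
By Proposition~\ref{KS}(2), naturality of the Kodaira--Spencer map gives
\[j\cdot\frac{\Delta}{\psi(\Delta)}=\lambda^d\mu^{-1}.\]
Combining these, we obtain an identity of forms over the fraction field of $B$:
\begin{equation}\label{residues}
\dlog j=(1-\kappa)\dlog\frac{\psi(\Delta)}{\Delta}+d\cdot\dlog\lambda.
\end{equation}

Let $\mathfrak{q}$ be a prime of height one in $B[1/p]$ containing $\psi(\Delta)$. Write $m\geq1$, $\epsilon$, and $n$ for the orders of $\psi(\Delta)$, $\Delta$, and $j$ at $\mathfrak{q}$. Taking residues in (\ref{residues}) gives
\[n=(1-\kappa)(m-\epsilon).\]
The discriminant is generically smooth in characteristic zero, and $B$ is flat over $\M$. So $\dd\Delta$ is part of a basis of differentials at each prime of height one in $B[1/p]$ containing $\Delta$. This shows that $\epsilon\leq1$. It also applies to the prime $\psi^{-1}(\mathfrak{q})$, which has height one because $\psi$ is finite flat. As $\psi^*\dd\Delta$ vanishes to order at least $m-1$ at $\mathfrak{q}$, we conclude that $n\geq m-1$.

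If $\epsilon=0$, then $m\kappa=m-n$ is a positive integer which is at most $1$. So $1/\kappa=m$, as required.

Otherwise $\epsilon=1$ for every such $\mathfrak{q}$. Then $(1-\kappa)(m-1)\geq m-1$, and so $m=1$ because $\kappa>0$. Thus $\psi(\Delta)$ divides $\Delta$ in $B[1/p]$. It then does so in $B$, as $\psi(\Delta)$ is nonzero in the domain $B/p$. Reducing modulo $p$, we find that $\Delta^p$ divides $\Delta$ in $B/p$. This is impossible for a nonzero nonunit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The case $d=2$ is $\tmf$, so let $d\geq3$. Part 1 follows from Propositions~\ref{ringatlas} and \ref{connective}. For $d\in\{3,4,6\}$, Propositions~\ref{einftyatlas} and \ref{connective} give an $\E_\infty$-realisation. Conversely, if an $\E_\infty$-realisation exists, then Propositions~\ref{extends} and \ref{divisors} show that
\[\frac1\kappa=\frac{2d}{d-2}=2+\frac{4}{d-2}\]
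is an integer. Hence $d\in\{3,4,6\}$.
\end{proof}

\begin{remark}
The negative half of the theorem excludes every $\E_\infty$-ring with the $\MU$-homology of Definition~\ref{realisation}, however it is constructed. It does use the formal group $\Gh$, and it says nothing about other formal groups over the same Hopf algebroid. We also do not determine for which finite $k$ the remaining realisations can be made into $\E_k$-rings.
\end{remark}

\section{Applications}\label{apps}

\subsection{Connective higher real $K$-theories}

\begin{cor}
For every odd prime $p$ there is a connective $p$-complete ring spectrum $\eo_{p-1}$ with the following properties.
\begin{enumerate}
\item Its Adams--Novikov $E_2$-page is the cohomology of the Gorbounov--Mahowald Hopf algebroid $(A,A[r])$.
\item With $X=\Sym^{p-1}(C\alpha_1)$, we have $\pi_*(\eo_{p-1}\otimes X)\simeq\Z_p[a_1,\ldots,a_{p-1}]$.
\item Its $K(p-1)$-localisation is a finite product of higher real $K$-theories, one of which is a form of $\mathrm{EO}_{p-1}$.
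\end{enumerate}
It can be taken to be an $\E_\infty$-realisation of $\M_{p-1}$ if and only if $p\leq7$.
\end{cor}

\begin{proof}
For $p=3$ these are standard properties of $\tmf$. Otherwise take $d=p-1$ in Theorem~\ref{main}. Part 1 follows from Lemma~\ref{cover}, and part 2 from Proposition~\ref{connective}.

For part 3, let $\widehat{\x}$ be the completion of $\x$ at its finitely many points of height $d$. It is a disjoint union of quotients of Lubin--Tate spaces by finite groups. There is a ring map $\eo_{p-1}\to\Otop(\x_\Delta)\to\Otop(\widehat{\x})$ with $K(d)$-local target. The argument of Lemma~\ref{chart} also computes the $\MU$-homology of the target. So the completed Morava $E$-homologies of source and target are both the functions on the pullback of $\widehat{\x}$ to Lubin--Tate space, and the map is a $K(d)$-equivalence. The factor at $\xi$ has geometric automorphism group $F=C_p\rtimes\mu_{(p-1)^2}$, the group defining $\mathrm{EO}_{p-1}$.
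\end{proof}

In particular, the spectrum whose existence is assumed in \cite{Hil08} exists after $5$-completion, and it is an $\E_\infty$-ring.

\subsection{Even $\E_\infty$-rings with polynomial homotopy groups}

\begin{cor}
Let $d\in\{3,4,6\}$, and let $p>d+1$ be a prime with $p\equiv1$ modulo $d$. There is a connective $\E_\infty$-ring $R$ with
\[\pi_*R\simeq\Z_p[a_2,\ldots,a_{d+1}],\qquad|a_i|=2di,\]
whose formal group is $\Gh$. The ring $\pi_*R$ is finite free over $\Z_p[v_1,\ldots,v_d]$.
\end{cor}

\begin{proof}
Here $X=\Sph$, so Propositions~\ref{einftyatlas} and \ref{connective} give $R$ with $\pi_*R=A'$. By Proposition~\ref{height}, $(p,v_1,\ldots,v_d)$ is a homogeneous regular sequence in $A'$ with finite quotient. This gives the last claim.
\end{proof}

For example, the Picard curves $y^3=x^4+a_2x^2+a_3x+a_4$ give a connective even $\E_\infty$-ring of height three with homotopy groups $\Z_p[a_2,a_3,a_4]$ at every prime $p\equiv1$ modulo $3$.

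\end{document}
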